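# Strongly fillable contact spheres without Liouville fillings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every sphere of odd dimension at least 7 carries infinitely many homotopically standard contact structures that are strongly fillable but not Liouville fillable. This answers a question of Bowden, Gironella, Moreno and Zhou in every dimension except 5. The examples come from lens spaces of large prime order by flexible surgery.

## 1. Introduction

A *strong filling* of a closed cooriented contact manifold is a compact symplectic manifold bounding it, with an outward Liouville field near the boundary that induces the contact structure. It is a *Liouville filling* if this field is defined everywhere.

**Previous results.** Strongly fillable manifolds without Liouville fillings were found by Ghiggini [G] in dimension 3 and by Zhou [Z1] in all higher dimensions; see also [GN, Z2]. These higher-dimensional examples are quotients of spheres by nontrivial finite groups.

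Bowden, Gironella, Moreno and Zhou [BGMZ] showed that other fillability phenomena need no topology. They constructed tight non-fillable spheres in dimensions at least 5, and Liouville but not Weinstein fillable spheres in dimensions at least 7. They left open whether a sphere of any dimension at least 5 can be strongly but not Liouville fillable. I know of no earlier example.

**Theorem A.** *Let $(M^{2n-1},\xi)$, $n\ge4$, be a closed, simply connected, Weinstein fillable contact manifold with $c_1(\xi)=0$, for example the standard sphere. Then $M$ carries infinitely many pairwise non-contactomorphic contact structures, homotopic to $\xi$ as almost contact structures, that are strongly fillable but not Liouville fillable.*

The case of $S^5$ is not settled here.

Index arguments usually control only those fillings whose first Chern class is torsion. Even for flexibly fillable manifolds, this hypothesis had been removed only in special cases [Z3]. We need the following result, in which ADC means asymptotically dynamically convex (see §2).

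**Theorem B.** *Let $Y$ be a simply connected ADC contact manifold of dimension at least 5. Suppose it has a Liouville filling $V$ with $c_1(V)=0$ and $SH(V;\mathbb Q)=0$. Then every Liouville filling of $Y$ has torsion first Chern class.*

**Method.** We take a lens space of large prime order $p$. It can be described as a contact cut of the standard sphere, resembling the contact blow-up of Casals, Pancholi and Presas [CPP].

We then remove its topology by flexible surgery, as [BGMZ] do for Bourgeois manifolds. Rabinowitz Floer cohomology mod $p$ still detects the lens space: it contains an invertible element of degree 2 in the image of the BV operator. A Liouville filling with torsion $c_1$ would make this element nilpotent. Seidel's connection on equivariant Floer cohomology excludes all other Liouville fillings.

## 2. The construction

Given a trivialization of the canonical bundle, a nondegenerate Reeb orbit has *degree* $|\gamma|=\mu_{CZ}(\gamma)+n-3$. A contact form is *$D$-positive* if all its closed orbits of period at most $D$ are nondegenerate and have positive degree. A contact manifold is *ADC* [La] if it has contact forms $\alpha_1\ge\alpha_2\ge\cdots$ such that $\alpha_i$ is $D_i$-positive and $D_i\to\infty$.

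### The lens space

Let $n\ge4$ and $m=\lfloor (n-1)/2\rfloor$, so that $m<n-2$. The polynomial
$$f(x)=(1-x^2)\Big(x^{n-2}+\sum_{0\le 2i\le m}x^{2i}\Big)$$
is congruent to $1$ modulo $x^{m+1}$. By Chebotarev's theorem it splits into linear factors modulo infinitely many primes $p>n$. For such a prime write
$$f\equiv\prod_{j=1}^n(1-w_jx)\pmod p,\qquad 0<w_j<p,\quad w_{n-1}=p-1,\quad w_n=1 .$$
The first $m$ elementary symmetric functions of the $w_j$ vanish mod $p$.

Let the circle act on $S^{2n-1}$ with weights $(w_1,\dots,w_{n-1},-p)$. On the equator $\{z_n=0\}$ this is a periodic Reeb flow, and the normal weight is $-p$. The action is free on the zero set of the moment map
$$\mu=\sum_{j<n}w_j|z_j|^2-p|z_n|^2 .$$
Let $L$ be the contact cut of $\{\mu\le0\}$. This is the blow-up of [CPP, §6], except that the flow on the equator may have exceptional orbits.

The symplectization of $L$ is $\{(z,\zeta)\ne0:\mu(z)+|\zeta|^2=0\}/S^1$, where $\zeta$ has weight $1$. The slice $z_n>0$ identifies it with $(\mathbb C^n\setminus0)/G$, where $G=\mathbb Z/p$ acts with weights $(w_1,\dots,w_n)$. So $L$ is a lens space.

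We have $G\subset SU(n-2)\times SU(2)$. In particular the canonical bundle of $L$ has a trivialization, unique up to homotopy. Give $L$ the contact form of an ellipsoid $\sum\pi|z_j|^2/a_j=1$ with rationally independent $a_j$. For $g=\operatorname{diag}(e^{2\pi i\vartheta_j})\in G$ with $0<\vartheta_j\le1$, put $\operatorname{age}(g)=\sum\vartheta_j$.

**Lemma 1.** *The Reeb orbits in the homotopy class $g$, ordered by period, have degrees $2\operatorname{age}(g)-2+2k$ for $k=0,1,\dots$. All these degrees are at least 2.*

*Proof.* The orbits lie on the coordinate axes. Their periods are $T=a_j(\vartheta_j+l)$ with $l\ge0$. The linearized flow is diagonal, and
$$\mu_{CZ}=n-1+2\operatorname{age}(g)+2\sum_i\lfloor T/a_i-\vartheta_i\rfloor .$$
For the $k$-th orbit the last sum is $k+1-n$. Each of the factors $SU(n-2)$ and $SU(2)$ contributes a positive integer to the age. ∎

### Removing the topology

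**Proposition 2.** *For $(M,\xi)$ as in Theorem A, there is a connected flexible Weinstein cobordism $X=X_p$ with $c_1(X)=0$, from a nonempty union of copies of $L$ to a contact manifold $(M,\xi_p)$, such that:*

1. *$\xi_p$ is homotopic to $\xi$, is ADC, and is strongly fillable;*
2. *restriction from $H^2(X;\mathbb F_p)$ is onto $H^2(M;\mathbb F_p)$, and is zero to $H^2(\partial_-X;\mathbb F_p)$.*

*Proof.* The Chern classes $c_1,\dots,c_m$ of $L$ vanish. The obstruction to stable triviality in $H^{2k}(L;\mathbb Z)=\mathbb Z/p$, multiplied by $(k-1)!$, is $\pm c_k$. Since $p>n$, the stable complex tangent bundle lifts to the $(n-1)$-connected cover $B$ of $BU$.

The bordism group $\Omega^B_{2n-1}$ is finite, because $B$ has no odd rational homology. So a nonempty union of copies of $L$ is $B$-bordant to the empty set. Surgery below the middle dimension makes the bordism $(n-1)$-connected.

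Remove a ball to get a cobordism $X_0$ from these copies to $S^{2n-1}$. The pair $(X_0,S^{2n-1})$ is $(n-1)$-connected. By [W], $X_0$ is therefore built on its negative boundary from handles of index at most $n$. Hence its stable complex structure comes from an almost complex structure extending the given one along that boundary.

The induced almost contact structure on $S^{2n-1}$ is stably trivial, and so is its inverse under connected sum. Every stably trivial almost contact structure on this sphere has a Stein filling, by [BCS, Theorem 1.2]. Let $F_0$ fill the inverse, and let $F$ be a Weinstein filling of $(M,\xi)$. Put $X=X_0\natural F_0\natural F$.

The existence h-principle [CE, Theorem 13.1] makes $X$ a flexible Weinstein cobordism in this almost complex class, with the given negative boundary. We order its handles by index. The contact structure $\xi_p$ on its positive boundary is homotopic to $\xi$.

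We have $H^k(X,M)=0$ for $k\le3$. This gives $c_1(X)=0$ and the surjectivity in (2). The other map in (2) factors through $H^2(X_0;\mathbb F_p)=0$.

By Lemma 1, $L$ is ADC. Subcritical and flexible surgeries preserve this property [La, Theorems 3.15, 3.17, 3.18]. Non-contractible orbits occur only until the 2-handles have been attached, and we grade them by the canonical bundle of $X$, as in [Zha, §3]. Thus $\xi_p$ is ADC.

Finally, resolving the isolated singularity of $B^{2n}/G$ gives a strong filling of $L$ [NP]. Attaching $X$ to copies of it gives a strong filling of $\xi_p$. ∎

## 3. Floer theory

We use the symplectic homology of cobordisms of Cieliebak and Oancea [CO], over a field, graded by $n-\mu_{CZ}$. The differential raises degree and lowers the action $\int x^*\lambda-\int H\,dt$.

### Neck stretching

Let $Y$ be a separating hypersurface on which $\lambda$ is a contact form. Suppose that the canonical bundle is trivialized on and above $Y$.

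Consider finitely many of the usual Floer moduli problems on genus zero surfaces with one output. They may have finite-dimensional parameter spaces, compactified by breaking. The asymptotic orbits lie in finite action windows $(a_i,b_i)$. The output window satisfies $a_0\ge a_i+\sum_{j\ne i}b_j$ for each input $i$, where the sum runs over the other inputs.

Assume that all Hamiltonians are constant on and below $Y$, and that the constant $C_i$ at the $i$-th end satisfies $-C_i<a_i$. Let $\nu$ be the expected dimension computed from the trivialization above $Y$.

**Lemma 3.** *There is $D$, depending only on bounds for the windows, with the following property. Suppose that $Y$ is $D$-positive, that the data above $Y$ are generic, and that the neck along $Y$ is long enough. Let $d\ge1$ be a lower bound for the degrees of the orbits of period at most $D$. Then:*

1. *every solution has $\nu\ge0$;*
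2. *a solution that does not stay above $Y$ has $\nu\ge d$;*
3. *a solution that maps a marked point, with position prescribed by the parameter, below $Y$ has $\nu\ge d+2$.*

*These statements persist under small perturbations of all the data.*

*Proof.* This is the argument of [BO1] and [CO, §9.5]. Take a limit of solutions as the neck length tends to infinity [BEHWZ].

A component above $Y$ cannot have a negative Reeb puncture in place of an input. Otherwise Stokes' theorem would bound the output action by $-C_i+\sum_{j\neq i}b_j<a_0$. The same estimate excludes breaking at constant orbits below $Y$. Working back from the output, we see that every component of the possibly broken Floer domain maps above $Y$.

These components have finitely many negative punctures, at Reeb orbits $\gamma_j$ whose periods are bounded in terms of the windows. They are regular for generic data, since the data near the Hamiltonian orbits can be perturbed. Their dimensions add up to at most $\nu-\sum|\gamma_j|$, so this number is nonnegative. This proves (1).

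In case (2) there is at least one puncture. In case (3) a puncture lies at the marked point, which lowers the dimension by 2 more. No regularity is needed for the curves below $Y$. Persistence follows from Floer compactness at a fixed neck length. ∎

### The groups

Call a Liouville cobordism $X$ *admissible* if its canonical bundle is trivialized and $\partial_-X$ is a possibly empty union of copies of $L$. On the completion $\widehat X$, use Hamiltonians that are linear at the positive end and equal to a large constant at the negative end.

By Lemma 1 and the proof of Lemma 3, moduli spaces of dimension at most 1 do not escape into the negative end. So the constructions of [CO] apply without a filling of $\partial_-X$, as explained in [CO, §9.5].

For compact $K\subset\widehat X$ put
$$SH_{(a,b)}(K)=\varinjlim_{H|_K<0}HF_{(a,b)}(H).$$
Inclusions induce restriction maps.

For a Liouville cobordism $Z\subset\widehat X$, we take window endpoints outside its action spectrum and set
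$$SH_{<c}=\varprojlim_a SH_{(a,c)},\qquad SH=\varinjlim_c SH_{<c}.$$
With $\epsilon>0$ smaller than all Reeb periods on $\partial Z$, the windows $(-\infty,-\epsilon)$, $(-\infty,\epsilon)$, $(-\epsilon,\infty)$ and $(\epsilon,\infty)$ define $SH_{<0}$, $SH_{\le0}$, $SH_{\ge0}$ and $SH_{>0}$. A hypersurface $Y$ counts as a trivial cobordism, and $SH(Y)$ is its Rabinowitz Floer cohomology.

We use the long exact sequences of windows and the following standard facts; see [CO, §§2, 5, 9, 10].

**(F1) Generators.** An orbit $\gamma$ of period $T$ on $\partial_+Z$ gives two generators of action approximately $T$, in degrees $2n-3-|\gamma|$ and $2n-4-|\gamma|$. An orbit on $\partial_-Z$ gives two of action approximately $-T$, in degrees $|\gamma|+2$ and $|\gamma|+3$. The remaining generators compute $SH_{(-\epsilon,\epsilon)}(Z)=H^*(Z)$.

**(F2) Boundaries.** Restriction to $\partial_+Z$ is an isomorphism in positive windows. Restriction to $\partial_-Z$ is an isomorphism in negative windows.

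**(F3) Invariance.** The groups do not depend on what lies above $\partial_+Z$. The five versions $SH,SH_{<0},\dots,SH_{>0}$ and their restriction maps are invariant under Liouville deformation. Put $Z^\sigma=Z\cup([\sigma,1]\times\partial_-Z)$. By the five lemma, $SH_{<c}(Z^\sigma)\cong SH_{<c}(Z)$ for $c>0$.

**(F4) Operations.** There are associative, graded commutative products
$$SH_{(a,b)}\otimes SH_{(a',b')}\to SH_{(\max(a+b',\,a'+b),\,b+b')},$$
a unit in $SH_{\le 0}$, and a BV operator $\Delta$ of degree $-1$. They are compatible with restrictions and changes of window. The operator $\Delta$ commutes up to sign with connecting maps. On $H^*(Z)$ the product is the cup product and $\Delta=0$.

Summing a geometric series gives:
$$\text{if } v\in SH(Z)\text{ comes from }SH_{<0}(Z),\text{ then }1+v\text{ is invertible.}\tag{3.1}$$

The Liouville flow embeds the symplectization of $\partial_+X$ in $\widehat X$. So each contact form on $\partial_+X$ defines a hypersurface in $\widehat X$, which we call a *level*.

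If $\partial_+X$ is ADC, then for every $D$ there is a $D$-positive level $Y$ below $\partial_+X$. It lies in some $X^\sigma$, so (F3) gives a restriction map
$$SH_{<c}(X)\to SH_{<c}(Y)\qquad(c>0).\tag{3.2}$$
This allows us to choose $c$ first and $D$ afterwards.

**Corollary 4.** *Let $X$ and $X'$ be admissible, with the same positive contact boundary. Fix finitely many finite windows, and let $Y$ be a $D$-positive level with $D$ large in terms of them. Then the groups of $Y$ in these windows are the same in $\widehat X$ and $\widehat X'$, compatibly with changes of window, the unit, products and $\Delta$. If $Y$ is simply connected, $X'$ may also be any Liouville filling with torsion $c_1$.*

*Proof.* Stretch the neck along the level $\frac12Y$, using the same data above it in both manifolds. Rigid solutions have $\nu=0$, so they stay above the neck. In the last case the orbits are contractible above the neck and $c_1$ vanishes on spheres, so $\nu$ is again the index. ∎

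## 4. The Floer cohomology of the lens space

**Proposition 5.**

1. *In characteristic different from $p$, $SH(L)=0$. In characteristic $p$, the unit is nonzero in $SH_{\ge0}(L)$.*
2. *There is $\eta\in SH^3(L;\mathbb F_p)$ such that $\Delta\eta$ is invertible.*

*Proof.* Work in $(\mathbb C^n\setminus0)/G$. The groups split according to homotopy classes $g\in G$.

(1) Lift the complex of contractible orbits of nonnegative action to $\mathbb C^n\setminus0$. The result is a complex of free modules over the group ring, in degrees at most $2n-1$. Its coinvariants are the original complex.

By Lemma 3, the lifted complex computes $SH_{\ge0}(S^{2n-1})$ for the filling by the ball. That group is the coefficient field $\mathbb K$, in degree $2n-1$. Indeed, $SH_{>0}$ of the ball has rank one and cancels $H^0(S^{2n-1})$.

The lifted complex is therefore a free resolution of $\mathbb K$. So the contractible part of $SH^0_{\ge0}(L)$ is $H_{2n-1}(G;\mathbb K)$. It is spanned by the unit, since contractible generators of positive action have negative degree. It is nonzero exactly in characteristic $p$. In other characteristics the unit of $SH(L)$ comes from $SH_{<0}$, and (3.1) gives $SH(L)=0$.

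(2) We obtain invertible elements from periodic Reeb flows, as in [U]. Fix $g\neq1$, and choose $\theta\in(0,\infty)^n$ with $\operatorname{diag}(e^{2\pi i\theta_j})=g$. Put $|\theta|=\sum\theta_j$ and $r=\pi\sum\theta_j|z_j|^2$. The flow of $r$ is a loop $\ell$ of symplectomorphisms.

Compute $SH(L)$ on the Morse–Bott level $\{r=1\}$. Composition with $\ell^{\pm1}$ takes the contractible orbits, including constants and reversed orbits, to those in class $g^{\pm1}$. It adds $\pm1$ to the action and $\mp2|\theta|$ to the degree. So in a small window around $\pm1$, the group in class $g^{\pm1}$ is a shifted copy of $H^*(L)$. Let $s_\pm$ correspond to $1\in H^0(L)$.

We claim that $s_+s_-=1$ in a small window around $0$. Near $r=1$, use the Hamiltonians $h(r)\pm(r-1)$ at the inputs and $2h(r)$ at the output, where $h$ has a nondegenerate minimum at $1$. The contributing solutions have arbitrarily small energy, so they stay near $\{r=1\}$.

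Choose a circle-valued function on the pair of pants with winding numbers $1,-1,0$ at the three ends. Composing it with $\ell$ gives a gauge transformation, which identifies the equation with the one for $(h,h,2h)$. That equation computes the cup product, which proves the claim.

Contractible generators of negative action have degree at least $2n$. So generators in class $g^{\pm1}$ with action below $\pm1$ have degree at least $\deg s_\pm+2n$. Hence $s_\pm$ lift to $SH(L)$, and the lifts are invertible by (3.1).

Apply this to $\theta$ and to $\theta+(1,0,\dots,0)$, using (F3). The quotient of the two elements $s_+$ is an invertible element of degree 2 in the trivial class. So the class $g$ contains invertible elements of every even degree. They are nonzero by (1).

Now return to the form of Lemma 1. Put $a=\operatorname{age}(g^{-1})=n-\operatorname{age}(g)\ge2$. By (F1), the class $g$ has exactly one generator in each degree. Those of degree at most $2a-1$ have positive action.

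The generators in degrees 3 and 2 are thus the pair $\check\gamma,\hat\gamma$ belonging to one good orbit $\gamma$. The group in degree 4 is nonzero, so $\check\gamma$ is a cycle. The class of $\hat\gamma$ spans the group in degree 2, so it is invertible.

Finally, $\Delta\check\gamma=\pm\kappa\hat\gamma$, where $\kappa$ is the multiplicity of $\gamma$ [BO2]. Since $g\ne1$, the prime $p$ does not divide $\kappa$. Take $\eta=[\check\gamma]$. ∎

## 5. Passing through flexible handles

Invariance of symplectic cohomology under flexible handles is known when the negative boundary has a Liouville filling [BEE]. We have no such filling, so we prove what we need directly.

Call a compact set *thin* if it is a finite union of compact sets, each contained in the hyperplane $\{z_n=0\}$ of some Darboux chart.

A compact submanifold of dimension at most $n$ with no Lagrangian tangent space is thin. Indeed, the symplectic orthogonal of each tangent space contains a symplectic plane. So the submanifold lies locally in a symplectic submanifold of codimension 2.

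**Lemma 6.** *If $K$ is compact and $A$ is thin, then $SH_{(a,b)}(K\cup A)\to SH_{(a,b)}(K)$ is an isomorphism.*

The proof uses Sikorav's trick. A related statement about Hamiltonian flows is due to Humilière [H].

*Proof.* By induction, assume $A\subset B'\times\{0\}$ in a chart $B\times\mathbb D(\rho)$, where $B'\Subset B\subset\mathbb C^{n-1}$ are balls. Fix $H$ with $a,b$ outside its action spectrum, and fix $C,\delta>0$.

*Step 1: a Hofer estimate.* We claim that the following holds for large $l$. If $0\le F\le C$ and $F$ is supported in $B'\times\mathbb D(1/l)$, then the flows of $H$ and $H-F$ have Hofer distance less than $\delta$ in the universal cover. We use the norm defined by $\int\max|H_t|\,dt$.

The path $(\phi_H^t)^{-1}\phi^t_{H-F}$ is generated by $-F_t\circ\phi_H^t$. Divide time into $l$ equal blocks. Conjugate the block starting at $t_0$ by $\phi_H^{t_0}$. It is then supported in $U=B''\times\mathbb D(C_1/l)$, where $B'\Subset B''\Subset B$ and $C_1$ is independent of $l$ and $F$.

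Divide this block into $k$ equal pieces $\psi_1,\dots,\psi_k$. For $l\gg k$, cut-off translations in the last coordinate give Hamiltonian maps $g_1,\dots,g_k$ of norm at most $C_2k^2/l^2$, with the sets $g_j(U)$ disjoint.

Replacing $\psi_j$ by $g_j\psi_jg_j^{-1}$ costs at most $2C_2k^2/l^2$. The new pieces have disjoint supports, so their product has norm at most $C/(lk)$. The total distance is therefore at most
$$2C_2k^3/l+C/k .$$
Choose $k$ large, and then $l$.

*Step 2: continuation maps.* Put $V^s_t=HF_{(a+t,b+t)}(H-sF)$ for $0\le s\le1$, defined by approximation from below if the Hamiltonian is degenerate. Take $\delta$ so small that $V^0_t$ is constant, of dimension $d$, for $|t|\le10\delta$.

By Step 1, each $V^s$ is $\delta$-interleaved with $V^0$. So $V^s_t\to V^s_{t'}$ has rank exactly $d$ whenever $t'-t\ge2\delta$ and $|t|,|t'|\le8\delta$.

For $t\in\{0,2\delta\}$, let $E^s_t$ be the image of $V^s_{t-2\delta}$ in $V^s_t$. Suppose $0<s'-s<\delta/C$. The shift $V^{s'}_t\to V^{s'}_{t+\delta}$ factors through the continuation map to $V^s_t$, and it is injective on $E^{s'}_t$. So continuation gives an isomorphism $E^{s'}_t\cong E^s_t$. Composing these, we get $E^1_t\cong V^0_t$.

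It follows that $HF_{(a,b)}(H-F)\to HF_{(a,b)}(H)$ is onto. Its kernel dies in
$$V^1_{2\delta}=HF_{(a,b)}(H-F+2\delta).$$

*Step 3: the limit.* For surjectivity, start with $H<0$ on $K$ and choose $F$ so that $H-F<0$ on $A$.

For injectivity, suppose that a class for $H'$ dies for $H\ge H'$, where $H'<0$ on $K\cup A$ and $H<0$ on $K$. Take $F=\chi(H-H')$, where $\chi$ is a cutoff equal to 1 on $A$. The class dies for $H-F+2\delta$. This Hamiltonian is negative on $K\cup A$ if $\delta$ was chosen small. ∎

**Proposition 7.** *For $X=X_p$, we have $SH(X)=0$ in characteristic different from $p$. There is $\eta\in SH^3(X;\mathbb F_p)$ with $\Delta\eta$ invertible.*

*Proof.* Both statements hold for a collar of $\partial_-X$, by Proposition 5. We show that they pass from $Z$ to $Z_1$, where $Z_1$ is obtained by attaching the next handle. Let $Z^+\subset Z_1$ be $Z$ with a short positive collar added.

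*Step 1: moving the handle near a thin set.* We find a thin set $A$ with the following property. For every compact neighbourhood $K$ of $Z^+\cup A$ in $Z_1$, there are $\sigma,t>0$ and an embedding
$$j:Z_1\to K^\sigma:=K\cup Z^\sigma$$
such that $j^*\lambda-e^{-t}\lambda$ is exact and $j|_Z$ is the time $-t$ Liouville flow.

For a subcritical handle, let $A$ be its core and let $j$ be the Liouville flow.

For a critical handle, $\partial_+Z$ is simply connected and the attaching sphere $\Lambda$ is loose. We use the following case of [EM, Theorem 2.2].

> Let $U$ be a simply connected exact symplectic manifold of dimension $2n\ge8$ with a negative Liouville end. Consider a properly embedded, formally Lagrangian $n$-plane that is a cylinder over a loose Legendrian sphere at that end. Then a compactly supported isotopy takes it to a Lagrangian embedding.

Perturb the core disc to the graph of a small multiple of $\chi\,x_1dx_2$. Here $\chi=0$ near $\Lambda$, and $\chi=1$ near the part of the core outside the interior of $Z^+$. Where $\chi$ is locally 1, the graph is nowhere Lagrangian. So the graph lies in $Z^+\cup A$ for a thin set $A$.

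Let $U$ consist of the negative symplectization of $\partial_+Z$, a short positive collar, and a regular neighbourhood of the graph in $K$. Extend the graph by the cylinder over $\Lambda$. It is formally Lagrangian, being a small perturbation of a Lagrangian.

The quoted theorem gives a Lagrangian disc in $U$, attached along the copy of $\Lambda$ to a backward Liouville translate of $Z$. By the Lagrangian neighbourhood theorem, this translation extends to a conformally symplectic embedding of a neighbourhood of the union of $Z$ and the core. The extension is exact, since the attaching sphere is connected. Precompose with a long backward Liouville flow to get $j$.

By (F3), $j$ induces a unital graded ring endomorphism $j^*$ of $SH(Z_1)$. It commutes with $\Delta$ and does not change restrictions to $Z$.

We also note that
$$SH_{(-\epsilon,b)}(K^\sigma)\cong SH_{(-\epsilon,b)}(K)\tag{5.1}$$
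when $\epsilon$ is less than $\sigma$ times the least period on $\partial_-Z$. To see this, slide the steep part of the Hamiltonian down the negative end. No action value crosses an endpoint of the window.

*Step 2: the restriction $SH(Z_1)\to SH(Z)$ is onto.* Represent a class of $SH_{\ge0}(Z)$ in $SH_{(-\epsilon,b)}(Z^+)$. By Lemma 6 and the definition as a direct limit, it extends to some neighbourhood $K$.

Choose $j$ for this $K$. After decreasing $\epsilon$, the class extends to $K^\sigma$ by (5.1), and we pull it back by $j$. So restriction is onto on $SH_{\ge0}$. It is an isomorphism on $SH_{<0}$ by (F2). The four lemma gives the claim.

*Step 3: if $v\in SH(Z_1)$ restricts to zero on $Z$, then $1+j^*v$ is invertible for some $j$.* For large $b$, the class $v$ vanishes in $SH_{(-\epsilon,b)}(Z^+)$. By Lemma 6 it vanishes on some $K$. Choose $j$ for this $K$. By (5.1), $j^*v$ vanishes in $SH_{\ge0}(Z_1)$. Now apply (3.1).

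*Conclusion.* If $SH(Z)=0$, take $v=-1$. Then $0$ is invertible, so $SH(Z_1)=0$.

If $\Delta\eta\cdot z=1$ in $SH(Z)$, choose lifts $\eta_1,z_1$ and take $v=\Delta\eta_1\cdot z_1-1$. Then $\Delta(j^*\eta_1)$ is invertible. ∎

## 6. The first Chern class of a filling

Theorem B is the case $\partial_-X=\emptyset$ of the next proposition. That case does not require $n\geq4$.

**Proposition 8.** *Let $X$ be admissible with $SH(X;\mathbb Q)=0$, and let $\partial_+X$ be simply connected and ADC. Then every Liouville filling $W$ of $\partial_+X$ has torsion first Chern class.*

*Proof.* Choose $c>0$ with $1=0$ in $SH_{<c}(X)$. Take a $D$-positive level $Y$ below $\partial_+X$, with $D$ large in terms of $n$ and $c$. Consider the windows
$$I_k=\big((k-3n)c-\epsilon,\ kc+\epsilon\big),\qquad 0\le k\le3n,$$
with $\epsilon$ small and generic. Put $b=3nc+\epsilon$.

The natural map $SH_{I_k}(Y)\to SH_{I_{k+1}}(Y)$ is multiplication by the unit viewed in $SH_{<c}(Y)$. By (3.2), it vanishes when computed in $\widehat X$.

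*Step 1: a polynomial coefficient ring.* Deform $W$ so that its boundary form is that of $Y$. Let $\Omega\subset W$ be the zero set of a generic section of $\det TW$ that extends the trivialization on and above $\frac12Y$. It is dual to $c_1(W)$.

Weight each Floer solution in $\widehat W$ by $Q^{-i}$, where $i$ is its intersection number with $\Omega$ and $\deg Q=-2$. We use $S^1$-equivariant complexes as in [S], with parameter $u$ of degree 2, modulo $u^n$.

Choose nearly autonomous Hamiltonians $H_W\le H_Y$ as in (F1), computing the groups of $W$ and $Y$ in our windows. They agree near and above $Y$ and have slope $b$ at infinity. Below $\frac12Y$, the Hamiltonian $H_Y$ is a large constant and $H_W$ is a constant close to zero. Stretch the neck along $\frac12Y$, and then perturb slightly to achieve transversality everywhere.

Lemma 3 applies to the following equivariant objects:

- the complexes $C_k$ of $H_Y$ in the windows $I_k$;
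- the unit cycle $e\in C_0$, defined by counting planes;
- the complex $C_+$ of $H_W$ in the window $(\epsilon,b)$;
- the continuation map from $C_+$ to the complex of $H_Y$ in that window.

A rigid solution of weight $Q^i$ has $\nu=2i$, so $i\ge0$. All these objects are therefore defined over
$$R=\mathbb Q[Q,u]/(u^n).$$
Solutions with $i=0$ stay above the neck. So modulo $\mathfrak m=(Q,u)$, the complexes $C_k$ are the non-equivariant complexes of $Y$ in $\widehat X$.

*Step 2: a primitive of the unit.* Modulo $\mathfrak m$, each map $C_k\to C_{k+1}$ is zero on cohomology, hence null-homotopic. Lift the homotopies to $R$. Each map is then homotopic to one with entries in $\mathfrak m$. So the image of $e$ in $C_{3n}$ is cohomologous to an element of $\mathfrak m^{3n}C_{3n}$.

By (F1), the generators of $C_{3n}$ have degree at most $2n$. Nonzero monomials in $\mathfrak m^{3n}$ have degree at most $-2n-4$. Since $e$ has degree zero, its image is a boundary.

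Project a primitive to the window $(\epsilon,b)$. In that window the continuation map is an isomorphism of graded $R$-complexes, because modulo $\mathfrak m$ it is triangular in action with identity diagonal. We obtain a cycle $x\in C_+$ of degree $-1$.

Now invert $Q$. The constant orbits of $H_W$ form a subcomplex, and the connecting map gives a class of degree zero
$$\partial x\in H^*(W;\mathbb Q)[Q^{\pm1},u]/(u^n).$$
By naturality, its restriction to $Y$ at $u=0$ is $1$. So the $H^0$-component of $\partial x$ is $1$ modulo $u$.

*Step 3: the connection.* We use Seidel's connection for exact manifolds [S, Theorem 2.2 and §6]. In our graded notation it is a chain map of degree 2 on the equivariant complex of $H_W$, of the form
$$\Gamma=-uQ\,\partial_Q+\iota .$$
Here $\iota$ is linear over $Q$ and $u$. It counts parametrized Floer cylinders with one marked point mapped to $\Omega$. Seidel writes the connection as $(u\deg-2\Gamma)|_{Q=1}$.

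For small slope, his theorem identifies $\Gamma$ with the quantum connection. Since $W$ is exact, this is
$$-uQ\,\partial_Q+c_1(W)\smile .$$
By the action filtration, $\Gamma$ preserves the subcomplex of constant orbits. By the maximum principle, it induces this operator on the cohomology of that subcomplex.

A cylinder that contributes to $\iota$ on $C_+$ with weight $Q^i$ has $\nu=2i+2$, before the incidence condition is imposed. Its marked point maps below the neck. Lemma 3(3) gives $\nu\ge3$, so $i\ge1$. Hence
$$\nabla=Q^{-1}\Gamma=-u\,\partial_Q+Q^{-1}\iota$$
preserves the complex $C_+$ over $R$, with $Q$ not inverted.

The operator $\nabla$ has degree 4. By (F1), $C_+$ vanishes in degrees above $(2n-4)+2(n-1)=4n-6$. Therefore $\nabla^nx=0$, and so
$$\big(-u\,\partial_Q+Q^{-1}c_1(W)\big)^n\,\partial x=0 .$$

Take the $H^2(W)$-component of this equation. As $u^n=0$, a nonzero term must use the factor $Q^{-1}c_1(W)$ exactly once and must start from the term $1$ of $\partial x$. That factor must act first, since $\partial_Q1=0$. The component is therefore
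$$(n-1)!\,u^{n-1}Q^{-n}\,c_1(W).$$
It follows that $c_1(W)=0$ in $H^2(W;\mathbb Q)$. ∎

## 7. Proof of Theorem A

Let $X=X_p$. Coefficients are now $\mathbb F_p$. For a level $Y$, let $X'\subset\widehat X$ be the cobordism between a sufficiently low copy of $\partial_-X$ and $Y$. We first record two facts about $Y$ in $\widehat X$.

**(a) The unit is nonzero in $SH_{\ge0}(Y)$.**

Otherwise $1\in H^0(Y)$ is hit by the connecting map from $SH_{>0}(Y)$. By (F2) and connectedness, the same holds for $X'$. Restricting to $\partial_-X'$ contradicts Proposition 5(1).

**(b) If $Y$ is $D$-positive and $\epsilon<a<D$, then every $v\in SH^2_{(-a,\epsilon)}(Y)$ satisfies $v^{n+2}=0$.**

The negative generators in this window have degree at least 3. So $v$ is determined by its image in $H^2(Y)$. By Proposition 2(2), that image extends to a class $\beta\in H^2(X')$ that vanishes on $\partial_-X'$.

The negative generators of $X'$ and $\partial_-X'$ have degree at least 4. So $SH^2_{\le0}=H^2$ for both, and we may regard $\beta$ as an element of $SH_{\le0}(X')$. It restricts to $v$ on $Y$ and to zero on $\partial_-X'$.

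The power $\beta^{n+1}$ vanishes in $H^*(X')$, so it comes from $SH_{<0}(X')\cong SH_{<0}(\partial_-X')$. Multiplication by $\beta$ is zero on this group. Hence $\beta^{n+2}=0$, which proves (b).

### There is no Liouville filling

Suppose that $W$ is a Liouville filling of $(M,\xi_p)$. By Propositions 7 and 8, $c_1(W)$ is torsion.

By Proposition 7, there are $c>0$ and $\eta,z\in SH_{<c}(X)$ such that $y=\Delta\eta$ has degree 2 and $yz=1$ in $SH_{<2c}(X)$. Put $N=2n+2$ and $a=2Nc$. Choose a $D$-positive level $Y$ below $\partial_+X$, with $D$ large in terms of $a$. Move window endpoints slightly off the spectrum where necessary.

Restrict $\eta,y,z$ to $SH_{(-a,c)}(Y)$ by (3.2). A product of $k\le 2N$ such classes lies in the window $(-a+(k-1)c,\,kc)$, which contains zero.

Deform $W$ so that $\partial W=Y$. By Corollary 4, the relations $y=\Delta\eta$ and $yz=1$ also hold in $\widehat W$. So do (b) and the nonvanishing of the unit in $SH_{(-\epsilon,2Nc)}(Y)$.

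Let $\bar\eta,\bar y$ be the images of $\eta,y$ in $SH_{(\epsilon,c)}(Y)\cong SH_{(\epsilon,c)}(W)$. The connecting map to $H^*(W)$ satisfies
$$\partial\bar y=\partial\Delta\bar\eta=\pm\Delta\partial\bar\eta=0,$$
because $\Delta$ vanishes on $H^*(W)$. So $\bar y$ lifts to a class $\tilde y\in SH^2_{(-a,c)}(W)$. Consequently
$$y=\tilde y|_Y+v,$$
where $v$ comes from $SH^2_{(-a,\epsilon)}(Y)$.

By (F1), all generators for $W$ in our windows have degree at most $2n$. Thus $\tilde y^{\,n+1}=0$. Together with (b), this gives $y^N=0$. Hence
$$1=(yz)^N=y^Nz^N=0\qquad\text{in }SH_{(-\epsilon,2Nc)}(Y),$$
a contradiction. So $\xi_p$ has no Liouville filling. By Proposition 2, it is strongly fillable and homotopic to $\xi$.

### Different primes give different structures

Suppose that $\xi_p$ and $\xi_{p'}$ are contactomorphic, with $p\ne p'$. By Proposition 7, $1=0$ in $SH_{<c}(X_{p'};\mathbb F_p)$ for some $c$.

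Take a $D$-positive level $Y$ below $\partial_+X_{p'}$, with $D$ large in terms of $c$. By (3.2), the unit vanishes in $SH_{(-\epsilon,c)}(Y)$ computed in $\widehat X_{p'}$. By Corollary 4, it also vanishes when computed in $\widehat X_p$. This contradicts (a).

Since §2 provides infinitely many primes, Theorem A follows. ∎
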